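# Sums of deficiencies of holomorphic curves of finite order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor depending only on $n$, how close the sum of deficiencies of a linearly non-degenerate holomorphic curve in $\mathbb P^n$ of order $\rho\ge1$ can come to Cartan's bound $n+1$. Away from the rationals with denominator at most $n+1$, the gap has size $\rho^{-1}(\log\rho)^{-n/(2n+2)}$. The least possible ramification has the same size. The logarithm comes from the growth of the Cauchy transform on unrectifiable sets.

## 1. Introduction and main results

Let $f:\mathbb C\to\mathbb P^n$ be a holomorphic curve, given by entire functions $f_0,\dots,f_n$ without common zeros. All curves in this paper are linearly non-degenerate, so their Wronskian $W$ does not vanish identically. The characteristic, and the proximity function of a hyperplane $H=\{\ell=0\}$, are
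$$T(r)=\frac1{2\pi}\int_0^{2\pi}\log\frac{\|f(re^{i\theta})\|}{\|f(0)\|}\,d\theta,\qquad m_f(r,H)=\frac1{2\pi}\int_0^{2\pi}\log\frac{\|\ell\|\,\|f\|}{|\ell(f)|}(re^{i\theta})\,d\theta .$$
The *order* of $f$ is $\limsup \log T(r)/\log r$, and the *deficiency* of $H$ is $\delta(H)=\liminf m_f(r,H)/T(r)$. Let $N_1(r)$ be the integrated counting function of the zeros of $W$. Cartan [2] proved that a transcendental curve of finite order satisfies
$$\sum_j\delta(H_j)+\limsup_{r\to\infty}\frac{N_1(r)}{T(r)}\le n+1 \tag{1.1}$$
for hyperplanes $H_j$ in general position. Let $\Lambda_n(\rho)$ be the supremum of $\sum\delta(H_j)$ over all curves of order $\rho$ and all such hyperplanes. The *deficiency problem* asks how $\Lambda_n(\rho)$ depends on $\rho$.

For $n=1$ and $\rho\le1$ it was solved by Edrei [6], using Baernstein's spread relation [1]. For larger orders, Drasin and Weitsman [4] constructed meromorphic functions with $2-\sum\delta$ comparable to $\operatorname{dist}(2\rho,\mathbb Z)/\rho$, and conjectured that they are extremal. Drasin [3] proved F. Nevanlinna's conjecture that $\sum\delta=2$ forces $2\rho$ to be an integer. Eremenko [7] obtained the same conclusion from $N_1=o(T)$, and in [8] he conjectured an analogue for curves. This was proved recently [9].

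**Theorem A (Eremenko, Zhang).** *If a transcendental curve in $\mathbb P^n$ of finite lower order satisfies $N_1(r)=o(T(r))$, then $T$ is regularly varying, the order $\rho$ is at least $1$, and $k\rho\in\mathbb Z$ for some $k\in\{2,\dots,n+1\}$.*

Theorem A gives no estimate for the remaining orders, and we know of no published one for general curves of order greater than one. Our purpose is to find the exact size of $n+1-\Lambda_n(\rho)$ in every dimension. For $\rho\geq 1$ put
$$d_k=\operatorname{dist}(k\rho,\mathbb Z),\qquad L=\sqrt{\log(e\rho)},\qquad \omega_n(\rho)=\frac1\rho\,\min_{2\le k\le n+1}\frac{d_k}{(1+d_kL)^{1-1/k}} .$$

**Theorem 1.1.** *There are constants $c,C>0$, depending only on $n$, such that for every $\rho\ge1$*
$$c\,\omega_n(\rho)\le n+1-\Lambda_n(\rho)\le C\,\omega_n(\rho).$$

If $d=\min d_k\le1/L$, the gap is comparable to $d/\rho$. If all $d_k$ stay away from zero, it is comparable to
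$$\rho^{-1}(\log\rho)^{-n/(2n+2)} .$$
Thus examples of the Drasin–Weitsman type lose an unbounded factor for large orders, and this factor has a different exponent in each dimension. We do not determine the exact value of $\Lambda_n(\rho)$.

By (1.1), Theorem 1.1 follows from the next two results.

**Theorem 1.2.** *For every $\rho\ge1$ there are a curve of order $\rho$ and at most $C$ hyperplanes in general position with $\sum\delta(H_j)\ge n+1-C\omega_n(\rho)$.*

**Theorem 1.3.** *Every curve of finite order $\rho\ge1$ satisfies*
$$\limsup_{r\to\infty}\frac{N_1(r)}{T(r)}\ge c\,\omega_n(\rho).$$

Theorem 1.3 is a quantitative form of the statement on the order in Theorem A. By Theorem 1.2 and (1.1), it is sharp up to the constant. Note that for $n\ge2$ a curve with $N_1\equiv0$ need not have maximal deficiency sum [8].

The proof of Theorem 1.3 uses two ideas from [9]: to rescale the differential equation of the curve at Pólya peaks, and to control its poles by polynomial approximation and the formulas of Karp and Purbhoo. We make this control linear in the number of poles and then apply the $T(1)$ theorem for the Cauchy transform. The examples rest on the four-corner Cantor set, which Garnett [10] used in the study of analytic capacity.

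*Structure of the article.* Section 2 collects the results that we quote. Section 3 contains the construction and proves Theorem 1.2. Section 4 proves Theorem 1.3.

## 2. Some preliminaries

We put $m=n+1$. The letters $c,C$ denote positive constants depending only on $n$, while $O(\cdot)$ and $o(\cdot)$ may depend on all fixed data. We write $D(z,r)$ for an open disc, $D_r=D(0,r)$, and $dA$ for area. For standard Nevanlinna theory see [11].

The function $T$ is convex in $\log r$, and $rT'(r)$ is the average over all hyperplanes $H$ of the number of points of $f^{-1}(H)$ in $D_r$. A curve of order $\rho\in(0,\infty)$ has *Pólya peaks* [5]: along some sequence $r\to\infty$,
$$\limsup T(re^x)/T(r)\le e^{\rho x}\qquad\text{for every }x\in\mathbb R. \tag{2.1}$$

*Differential equations.* An $m$-dimensional space $V$ of holomorphic functions with Wronskian $W$ is the solution space of
$$y^{(m)}+A_1y^{(m-1)}+\dots+A_my=0 .$$
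Here $A_k=\pm W_k/W$, where $W_k$ is a maximal minor of the matrix of derivatives of orders $0,\dots,m$ of a basis. With $h=W^{1/m}$ and $A_0=1$, the functions $y/h$ solve
$$v^{(m)}+Q_2v^{(m-2)}+\dots+Q_mv=0,\qquad Q_k=\sum_{j=0}^k\binom{m-j}{k-j}A_j\frac{h^{(k-j)}}{h}. \tag{2.2}$$
The functions $Q_kW^k$ are holomorphic. The $Q_k$ do not change when $V$ is multiplied by a function, and they transform as $k$-differentials under affine changes of variable.

The next result is due to Mukhin, Tarasov and Varchenko [15]; see also [17] and [13, Theorem 1.3].

**Theorem 2.1.** *Suppose that $V$ consists of polynomials, and let $z_1,\dots,z_s$ be the zeros of $W$, with multiplicity. For $X\subset\{1,\dots,s\}$ put $\alpha_X=\sum\operatorname{sgn}(\pi)\pi$, summed over the permutations of $X$. Then some unit vector $e$ in a unitary representation of the symmetric group satisfies*
$$\sum_{|X|=k}\ \prod_{i\in X}(z-z_i)^{-1}\,\alpha_Xe=(-1)^kA_k(z)\,e,\qquad 1\le k\le m.$$

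Taking the inner product with $e$ gives
$$A_k(z)=\sum_{|X|=k}c_X\prod_{i\in X}(z-z_i)^{-1},\qquad |c_X|\le k!. \tag{2.3}$$

*The Cauchy transform.* Let $\mathbf c(z_1,z_2,z_3)$ be the reciprocal of the circumradius of three points. Melnikov's identity [14] is
$$\mathbf c(z_1,z_2,z_3)^2=\sum_{\pi\in S_3}\frac1{(z_{\pi1}-z_{\pi2})\overline{(z_{\pi1}-z_{\pi3})}}. \tag{2.4}$$
We use the following theorem of Tolsa and of Nazarov, Treil and Volberg; see [16], [19] and [20, Chapters 2 and 3].

**Theorem 2.2.** *Suppose that $\nu(D(z,r))\le r$ for all discs and $\iiint_{S^3}\mathbf c^2\,d\nu^3\le\nu(S)$ for all squares $S$. Then the truncations of the operator $\phi\mapsto\int\phi(\xi)(z-\xi)^{-1}d\nu(\xi)$ are bounded on $L^p(\nu)$, $1<p<\infty$, by a constant depending only on $p$.*

**Lemma 2.1.** *If $\nu(D(z,r))\le C\min(1,r,\rho r^2)$ for all discs, then this operator has norm at most $C_pL$ on $L^p(\nu)$.*

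*Proof.* A circumradius is at least half of each side. Hence for every $z$,
$$\iint\mathbf c(z,\xi,\xi')^2\,d\nu(\xi)d\nu(\xi')\le8\int_0^\infty\nu(D(z,r))^2\,\frac{dr}{r^3}\le CL^2 .$$
Apply Theorem 2.2 to $\nu/(CL)$ with $C$ large. ∎

Finally, we need Hörmander's theorem [12].

**Theorem 2.3.** *Let $U$ be subharmonic and $\varphi$ smooth in a disc, with $\Delta\varphi\ge\lambda>0$. Then $\bar\partial$ has a linear right inverse $S$ with $\int|Sh|^2e^{-2U-\varphi}dA\le4\lambda^{-1}\int|h|^2e^{-2U-\varphi}dA$.*

## 3. Construction of curves with large deficiency sum

In this section $z=e^\zeta$ and $\zeta=x+i\theta$. We identify $2\pi i$-periodic functions of $\zeta$ with functions of $z$, and write $\langle v\rangle(x)$ for the mean of $v$ in $\theta$.

### 3.1. From subharmonic functions to curves

**Proposition 3.1.** *Let $\rho\ge1$, $q\ge m$ and $0\le\varepsilon\le1/(2q)$. Let $v_1,\dots,v_q$ be real, locally Lipschitz, $2\pi i$-periodic functions of $\zeta$, and put $u=\max v_j$. Suppose that:*

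1. *$|v_j|+|\nabla v_j|=O(e^{\rho x})$, and $\langle u\rangle\ge c_0e^{\rho x}$ for some $c_0>0$.*
2. *For every disc of some fixed radius there is a set $B$ of $m$ indices such that, on this disc, $\sum_Bv_j=0$, $\max_Bv_j=u$, and $v_j=u$ for $j\notin B$.*
3. *$\Delta v_j\ge-E$, where $E\ge0$ is continuous and periodic, $E=O(e^{\rho x})$, and $\langle E\rangle\le\varepsilon c_0\rho^2e^{\rho x}$. If $\rho$ is an integer, then $E=0$.*

*Then for any hyperplanes $H_1,\dots,H_q$ in general position there is a curve of order $\rho$ with*
$$\delta(H_j)\ge\liminf_{x\to\infty}y_j(x)-2m\varepsilon,\qquad y_j=\langle u-v_j\rangle/\langle u\rangle .$$

Condition 2 gives $\sum_j(u-v_j)=mu$, so $\sum_j y_j=m$.

*Proof.* Let $\Psi$ be the canonical potential of genus $\lfloor\rho\rfloor$ of the measure $E\,dx\,d\theta/2\pi$. In the $z$-plane this measure has density $O(|z|^{\rho-2})$, and it vanishes if $\rho$ is an integer. Thus $\Psi(0)=0$ and $|\nabla\Psi|=O(|z|^{\rho-1})$. Jensen's formula gives $0\le\langle\Psi\rangle\le\varepsilon\langle u\rangle$. The functions $V_j=v_j+\Psi$ are subharmonic in the $z$-plane.

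Write $H_j=\{\ell_j=0\}$, and for $y\in\mathbb C^m$ put
$$|y|_z^2=\sum_j|\ell_j(y)|^2e^{-2V_j(z)} .$$
Let $w(z)=1+|z|$. Cover the plane, with bounded overlap, by $D_2$ and by discs of radius comparable to $w$ on which condition 2 applies. On each of the latter, the forms $\ell_j$, $j\in B$, are coordinates on $\mathbb C^m$, and $|y|_z^2$ is uniformly comparable to the part of the sum with $j\in B$. On $D_2$ it is comparable to $\|y\|^2$.

Let $\varphi=A(1+|z|^2)^{1/4}$, so that $\Delta\varphi\ge cAw^{-2}$. Applied to each coordinate, Theorem 2.3 gives on the $i$-th disc a right inverse $S_i$ of $\bar\partial$ with
$$\int|S_ih|_z^2\,w^{-2}e^{-\varphi}dA\le\frac{K}{A}\int|h|_z^2\,e^{-\varphi}dA,$$
where $K$ does not depend on $i$ or $A$. Take a subordinate partition of unity with $|\nabla\chi_i|=O(1/w)$, and put $S=\sum\chi_iS_i$. Then $\bar\partial S=I+R$, where $R=\sum(\bar\partial\chi_i)S_i$ has norm $O(A^{-1/2})$ for the integral on the right. Fix $A$ so large that $I+R$ is invertible. Then $\bar\partial y=h$ has a solution with $\int|y|_z^2w^{-2}e^{-\varphi}dA<\infty$ for every smooth compactly supported $h$.

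Let $\chi$ be a smooth compactly supported function equal to $1$ near $0$. Solve $\bar\partial y=z^{-m}\bar\partial\chi\cdot(1,z,\dots,z^n)$, and put
$$f=\chi\cdot(1,z,\dots,z^n)-z^my .$$
This vector is entire and $W(0)\ne0$. On discs of radius $|z|^{1-\rho}$ the $V_j$ oscillate by $O(1)$, so the mean value inequality gives
$$\log|\ell_j(f)|\le V_j+o(|z|^\rho). \tag{3.1}$$
Dividing out common zeros does not change the proximity functions and can only decrease the characteristic. Hence $T(r)\le(1+\varepsilon+o(1))\langle u\rangle$.

At each point, compute $W$ in the coordinates $\ell_j$, $j\in B$. Bound one coordinate with $v_j=u$ by $\|\ell_j\|\|f\|$, and the others by (3.1). This gives
$$\log|W|\le\log\|f\|+n\Psi-u+\mathcal L+o(|z|^\rho),$$
where $\langle\mathcal L\rangle=O(\log r)$ by the lemma on the logarithmic derivative. Since $\langle\log|W|\rangle\ge\log|W(0)|$, we get $\langle\log\|f\|\rangle\ge\langle u\rangle-n\langle\Psi\rangle-o(r^\rho)$. By (3.1),
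$$m_f(r,H_j)\ge(y_j-m\varepsilon-o(1))\langle u\rangle .$$
Summing over $j$ and using $q\varepsilon\le1/2$ shows that $T(r)$ is at least a constant times $r^\rho$. So the order is $\rho$. The bound on $\delta(H_j)$ follows, as $0\le y_j\le m$. ∎

### 3.2. The models, and orders close to the admissible ones

Fix the $k$ at which the minimum defining $\omega_n(\rho)$ is attained. Write $k\rho=s+\beta$ with $s\in\mathbb Z$ and $|\beta|=d_k$; note that $s\ge k$. Our models imitate the subdominant solutions of linear differential equations [18].

Let $F$ be smooth, with $G=e^{k\rho\zeta}F$ of period $2\pi i$, and let $\tau>0$. We consider two cases:

* (I) $F=e^{-i\beta\theta}$ and $\tau=1/2$.
* (II) $F$ and its first two derivatives are bounded, and $|\nabla F|\le\tau\rho/100$.

In both cases we can move vertically from any point with $|F|>\tau/2$, in either direction, until $\arg G$ has changed by $2\pi k$. The segment has length at most $9/\rho$. Along it $\arg G$ increases strictly with $\theta$, and $|F|$ changes by less than $\tau/10$.

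A *line* is a component of $\{G>0,\ |F|>\tau/2\}$. It is a graph over an open interval of the $x$-axis. Two lines are *neighbours* if they are joined by a vertical segment along which $\arg G$ changes by at most $2\pi(k-1)$. Suppose that the lines are coloured $2\pi i$-periodically, with finitely many colours, so that neighbours have different colours.

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
$$\psi=\chi(|F|/\tau),\qquad u=\psi\max\{\operatorname{Re}g: g^k=G\}.$$
From a point $\zeta$ with $|F(\zeta)|>0.8\tau$, move downwards and list the first $k$ lines met. For a listed line $\Gamma$, let $g_\Gamma$ be the branch of $G^{1/k}$ that is positive on $\Gamma$, continued along this segment. The values $g_\Gamma(\zeta)$ are the $k$ roots of $G(\zeta)$. For each colour $j$ put
$$v_j(\zeta)=\begin{cases}\psi\operatorname{Re}g_\Gamma&\text{if a listed line }\Gamma\text{ has colour }j,\\ u&\text{otherwise.}\end{cases}$$
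Put $v_j=0$ where $|F|\le\tau$. Finally, add $m-k$ further functions $v_j\equiv0$.

The list changes only when $\zeta$ crosses a line. Then one line leaves it and another enters. Both carry the branch that is positive at the crossing, and this branch has the largest real part nearby. So the formulas for the $v_j$ are unaffected.

It follows that on small discs of a fixed radius each $v_j$ is equal to $0$, to $u$, or to $\psi\operatorname{Re}g$ for one branch $g$. Condition 2 holds with $B$ consisting of the listed colours and the $m-k$ extra indices, because the roots of $G$ sum to zero. Also $\Delta v_j\ge-E$, where
$$E=|\Delta(\psi G^{1/k})|=4e^{\rho x}\,|\rho\,\bar\partial\Xi+\partial\bar\partial\Xi|,\qquad \Xi=\psi F^{1/k}. \tag{3.2}$$

*Proof of Theorem 1.2 when $d_kL\le1$ or $\rho$ is bounded.* Here $\omega_n(\rho)$ is comparable to $d_k/\rho$. Use case (I). There are $s$ horizontal lines per period. Divide them into blocks of between $k$ and $2k-1$ consecutive lines, and colour each block $1,2,3,\dots$ in order. Then neighbours have different colours and $q\le C$.

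We have $\langle u\rangle\ge ce^{\rho x}$ and $E\le C\rho d_ke^{\rho x}$, and the $y_j$ are constant. Proposition 3.1 with $\varepsilon=Cd_k/\rho$ gives the result if $\varepsilon\le1/(2q)$. Otherwise $\omega_n(\rho)\ge c$, and after enlarging $C$ any curve of order $\rho$ will do. ∎

### 3.3. A Cantor set

To improve on case (I), we want $\bar\partial F$ to be supported where $|F|$ is large.

A *cell* of generation $l$ is a word $S=(a_0,\dots,a_{l-1})$ in the letters $0,1,2,3$. Put
$$z_S=\frac{1+3i}8\sum_{t<l}4^{-t}i^{a_t},\qquad D_S=\overline{D(z_S,0.6\cdot4^{-l})},\qquad B_S=D(z_S,0.1\cdot4^{-l}).$$
The discs of the four children of $S$ lie in $D_S$; call their union $D_S^*$. They are at distance at least $0.1\cdot4^{-l}$ from each other and from $B_S$, and no straight line meets three of them. The real parts of the centres of generation $l$ are distinct and spaced $4^{-l}$ apart.

Let $Z$ be the limit set, and $\nu$ the probability measure on $Z$ with $\nu(D_S)=4^{-l}$. Grouping cells by their last common ancestor gives
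$$\sum_{S'\ne S}4^{-2l}|z_S-z_{S'}|^{-2}\le C, \tag{3.3}$$
where $S$ and $S'$ have generation $l$.

**Lemma 3.1.** *There are absolute constants $p_0\in(0,1)$ and $c_1>0$ with the following property. For every $l\ge1$ and $w\in\mathbb C$ there are numbers $h_R\in[0,1]$, indexed by the cells of generation $l$ and with average $p_0$, such that*
$$X(R)=\sum_{R'\ne R}\frac{(1+h_{R'})4^{-l}}{z_R-z_{R'}}$$
*satisfies $|w+X(R)|\ge c_1\sqrt l$ whenever $h_R>0$.*

*Proof.* First let the $h_R\in[0,1]$ be arbitrary. Choose $R$ at random with probability proportional to $1+h_R$. By antisymmetry, $\mathbb EX=0$.

Expand $\mathbb E|X|^2$ and use (2.4). For each cell of generation $t<l$, the triples of centres lying in three different children have $\mathbf c\ge c4^t$ and total weight at least $c4^{-3t}$. So each generation contributes at least $c$, and $\mathbb E|X|^2\ge cl$.

Again by antisymmetry, the conditional expectation of $X$ on a cell $S$ is the mean over $S$ of the terms with $R'$ outside $S$. The sum of these terms oscillates by at most $C$ on $D_S$. On the disc of a child of $S$, it differs by at most $C$ from the corresponding sum for that child. Thus these conditional expectations form a martingale with bounded increments, and $\mathbb E|X|^4\le Cl^2$.

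Now apply the Paley–Zygmund inequality to $|w+X|^2$. It gives $p_0$ and $c_1$, independent of $w$, $l$ and $h$, such that $|w+X(R)|\ge2c_1\sqrt l$ for a proportion at least $p_0$ of the cells.

Therefore the numbers $\chi_R=\chi(|w+X(R)|/(c_1\sqrt l))$ have average $\bar\chi\ge p_0$. The map $(h_R)\mapsto(p_0\chi_R/\bar\chi)$ sends the unit cube continuously into itself. A fixed point, which exists by Brouwer's theorem, has the required properties. ∎

**Lemma 3.2.** *Let $N$ be a large integer, $\gamma=1-1/k$, $\tau_0=N^{-4k}$, and $|w\pm\pi i/2|\ge1$. There is a smooth function $\Phi$ on $\mathbb C$ such that*
$$\Phi=w\mp\pi i/2\ \text{ for }\pm\theta\ge N+1,\qquad|\Phi-w|\le CN,\qquad|\nabla\Phi|+|\nabla^2\Phi|\le e^{CN},$$
*and for every $x$,*
$$\int_{\mathbb R}\frac{|\bar\partial\Phi|}{\max(|\Phi|,\tau_0)^\gamma}\,d\theta+\tau_0^{-\gamma}\int_{|\Phi|\le2\tau_0}|\nabla\Phi|\,d\theta\le CN^{-\gamma/2}. \tag{3.4}$$

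*Proof.* Let $K(\zeta)=\frac\pi2\cot\frac{\pi\zeta}2$. It has period $2$ and tends exponentially to $\mp\pi i/2$ as $\theta\to\pm\infty$. The difference $K(\zeta)-1/\zeta$ is holomorphic in $D_2$. We construct a smooth probability measure $\sigma$ and put $\Phi=w+K*\sigma$ for $|\theta|\le N$. For $N\le|\theta|\le N+1$ we interpolate to the limiting constants by a cutoff. There $|\Phi|\ge1/2$ and $|\bar\partial\Phi|\le Ce^{-N}$, which is harmless.

*Step 1: the measure.* Put
$$t_j=(1+p_0)^{-j},\qquad\lambda_j=\lceil N/(j+1)^2\rceil,\qquad l_j=\lambda_0+\dots+\lambda_{j-1}.$$
Let $J$ be the first index with $t_J\le\tau_0$. Then $J\le C\log N$ and $l_J\le3N$, and all $\lambda_j$ with $j<J$ are large. Let $\mu_R$ be a fixed smooth probability density, rescaled to have support in $B_R$. We call its multiples *bumps*.

Starting from $\sigma_0=\nu$, we define measures $\sigma_j$, each equal to $t_j\nu$ plus bumps of generations $l_1,\dots,l_j$. They satisfy
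$$\sigma_j(D_S)\le2t_i4^{-l}\quad\text{if $S$ has generation }l\in[l_i,l_{i+1}),\ i\le j. \tag{3.5}$$

Suppose that $\sigma_j$ is defined, and let $S$ have generation $l_j$. We claim that
$$\Phi_S=w+K*(\sigma_j-t_j\nu|_{D_S})$$
oscillates by at most $Ct_j$ on $D_S^*$. The bump in $B_S$ contributes at most $Ct_j$. By (3.5), the mass that separates from $S$ at generation $l<l_j$ is at most $2\cdot2^{l_j-l}t_j4^{-l}$. It lies at distance at least $c4^{-l}$, so it contributes at most $C2^{l-l_j}t_j$ to the oscillation. The regular part of $K$ contributes at most $C4^{-l_j}\le Ct_j$. Summing proves the claim.

Let $w_S$ be a value of $\Phi_S$ on $D_S^*$. Apply Lemma 3.1, with $l=\lambda_j$ and $w=w_S/t_{j+1}$, to the descendants $R$ of $S$ of generation $l_{j+1}$. The sum $X(R)$ is invariant under the rescaling. Replace
$$t_j\nu|_{D_S}\qquad\text{by}\qquad t_{j+1}\nu|_{D_S}+t_{j+1}4^{-l_{j+1}}\sum_Rh_R\mu_R .$$
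The two measures have equal mass. Doing this for all $S$ defines $\sigma_{j+1}$, and (3.5) persists. Finally, we obtain $\sigma$ from $\sigma_J$ by replacing $t_J\nu$ with $t_J4^{-l_J}\sum\mu_R$, summed over the cells of generation $l_J$.

*Step 2: $\Phi$ is large on the bumps.* Let $S$ and $R$ be as above. On $B_R$,
$$\Phi=\Phi_S+\sum_{S'\ne S}K*(\sigma-\sigma_j)|_{D_{S'}}+K*\sigma|_{D_S^*} .$$
The measures in the middle sum have mass zero and variation at most $2t_j4^{-l_j}$. By (3.3) this sum is at most $Ct_j$.

In the last term, each descendant $R'$ has $\sigma(D_{R'})=t_{j+1}(1+h_{R'})4^{-l_{j+1}}$. The part with $R'=R$ contributes at most $Ct_j$. By (3.3), the other parts give $t_{j+1}X(R)$ with an error of at most $Ct_j$. Hence
$$|\Phi|\ge t_{j+1}c_1\sqrt{\lambda_j}-Ct_j\ge ct_j\sqrt{\lambda_j}\qquad\text{on }B_R,\text{ if }h_R>0 .$$

For $|\theta|<N$, the function $\bar\partial\Phi/\pi$ is the periodic extension of $\sigma$. A vertical line meets at most one bump of each generation. So the first integral in (3.4) is at most
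$$C\sum_{j<J}t_j^{1/k}\lambda_j^{-\gamma/2}+Ct_J\tau_0^{-\gamma}+Ce^{-N}\le CN^{-\gamma/2}.$$

*Step 3: the second integral.* Put $r(\zeta)=\min(1,\operatorname{dist}(\zeta,Z+2\mathbb Z))+4^{-l_J}$. By (3.5), $\sigma$ gives mass at most $Ct$ to discs of radius $t$. A bump of generation $l$ is smooth at scale $4^{-l}$ and lies at distance comparable to $4^{-l}$ from $Z$. Therefore
$$|\Phi-w|\le CN,\qquad|\nabla^j\Phi|\le Cr^{-j}\quad(1\le j\le2k).$$
A vertical line passes within $4^{-l}$ of only boundedly many discs of generation $l$. Hence $\int_{|\theta|\le N+1}d\theta/r\le CN$.

We can thus divide the segment $|\theta|\le N+1$ into at most $CN\tau_0^{-1/(2k)}$ intervals $I$ of length comparable to $\tau_0^{1/(2k)}r$. On each, the Taylor polynomial $\Pi(\theta)$ of $\Phi$ of degree $2k-1$ satisfies
$$|\Phi-\Pi|\le C\tau_0,\qquad|\partial_\theta\Phi-\Pi'|\le C\tau_0/|I| .$$
The real and imaginary parts of $\Pi$ have at most $2k$ intervals of monotonicity. So the integral of $|\partial_\theta\Phi|$ over $I\cap\{|\Phi|\le2\tau_0\}$ is at most $C\tau_0$. Consequently,
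$$\tau_0^{-\gamma}\int_{|\Phi|\le2\tau_0}|\partial_\theta\Phi|\,d\theta\le CN\tau_0^{1/(2k)}=C/N .$$
Since $|\nabla\Phi|\le C|\partial_\theta\Phi|+C|\bar\partial\Phi|$, this and Step 2 prove (3.4). ∎

### 3.4. The remaining orders

*Proof of Theorem 1.2 when $d_kL>1$ and $\rho$ is large.* Let $N=\lfloor c_2\log\rho\rfloor$, with $c_2>0$ so small that all quantities $e^{CN}$ below are at most $\sqrt\rho$. Put
$$p=4k,\qquad\alpha=-\frac{2\pi\beta}p,\qquad a=\frac{1-e^{i\alpha}}{\pi i},\qquad w=\frac1a-\frac{\pi i}2 .$$
Then $|a|\le1$, and $|a|$ is comparable to $d_k$. With $\Phi$ from Lemma 3.2, put $F_*(\zeta)=a\Phi(e^N\zeta)$ and $\eta=(N+1)e^{-N}$. Then $|F_*|\le CN$. Moreover $F_*=1$ for $\theta\le-\eta$, and $F_*=e^{i\alpha}$ for $\theta\ge\eta$.

Let $b=(2\pi\lfloor s/p\rfloor-\alpha)/(k\rho)$. Then $pb\le2\pi$, and $b$ is close to $2\pi/p$. Define
$$F(\zeta)=\prod_{j=0}^{p-1}F_*(\zeta-ijb)\qquad\text{for }-b/2\le\theta\le2\pi-b/2,$$
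and extend it by $F(\zeta+2\pi i)=e^{-2\pi i\beta}F(\zeta)$. Then $F$ is smooth and $G=e^{k\rho\zeta}F$ is periodic. We are in case (II), with $\tau=|a|\tau_0$. Outside the $p$ *walls* $|\theta-jb|\le\eta$, the function $F$ is locally constant and has modulus one. The choice of $b$ gives
$$G(\zeta+ib)=G(\zeta)\qquad\text{for }-3b/4\le\theta\le(p-5/4)b. \tag{3.6}$$

*Colouring.* Outside the walls the lines are complete horizontal lines. So each line of one period lies either in one of the bands $(j-\frac12)b\le\theta<(j+\frac12)b$, $0\le j<p$, or in the remaining strip. That strip contains $s-p\lfloor s/p\rfloor<p$ lines, and we give each of them its own colour.

By continuity, two lines that are neighbours at one value of $x$ are neighbours wherever both are defined. In a finite family of lines of band $0$, take one whose interval has the largest left endpoint. All its neighbours in the family are defined on an initial part of this interval, so there are at most $2k-2$ of them. By induction and compactness, band $0$ can be coloured with the numbers $0,\dots,2k-2$.

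If a line of band $0$ has colour $t$, give its translate by $ijb$ the *main* colour $2t+j\pmod p$. Adjacent bands use main colours of opposite parity. So neighbours always have different colours, and $q\le C$.

*The functions $y_j$.* The region outside the walls contributes a constant, at least $c$, to $e^{-\rho x}\langle u\rangle$. The walls contribute between $0$ and $C\eta N$.

For a colour of the remaining strip, $e^{-\rho x}\langle u-v_j\rangle$ is a constant of size at most $C/\rho$. So its $y_j$ oscillates by at most $C\eta N/\rho$. The extra indices have $y_j=1$.

Each line of band $0$ has exactly one translate of each main colour. By (3.6), all main colours therefore have the same $y_j$. Since $\sum y_j=m$, it follows that
$$\sum_j\liminf y_j\ge m-C\eta N/\rho. \tag{3.7}$$

*The error term.* The integrals in (3.4) are invariant under rescaling. By the chain rule,
$$\langle|\bar\partial\Xi|\rangle\le Cd_k^{1/k}N^{-\gamma/2},\qquad|\partial\bar\partial\Xi|\le e^{CN}\le\sqrt\rho .$$
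As $N$ is comparable to $L^2$ and $d_kL>1$, formula (3.2) gives
$$\langle E\rangle\le C\rho\,d_k^{1/k}L^{-\gamma}e^{\rho x}\le C\rho^2\omega_n(\rho)e^{\rho x}.$$
Also $\rho\,\omega_n(\rho)\ge1/(2L)$, so the loss in (3.7) is at most $C\omega_n(\rho)$. Proposition 3.1, with $\varepsilon=C\omega_n(\rho)$, completes the proof. ∎

## 4. Ramification of holomorphic curves

We now prove Theorem 1.3. Throughout, $k$ ranges over $2,\dots,m$.

### 4.1. A local estimate

The following lemma says that the $Q_k$ are nearly holomorphic where $W$ has few zeros. Its essential feature is the first power of $M$ in (b).

**Lemma 4.1.** *Let $V$ be an $m$-dimensional space of functions holomorphic near $\overline{D_8}$. Let $M$ be the number of zeros of $W$ in $D_8$, and put*
$$a=1+M+\sum_k\int_{D_8}|Q_k|^{1/k}dA .$$

*(a) Every non-zero $y\in V$ has at most $Ca$ zeros in $D_3$.*

*(b) There are holomorphic functions $H_k$ in $D_3$ with $\int_{D_3}|Q_k-H_k|^{1/k}dA\le C(Ma^{k-1})^{1/k}$.*

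*Proof.* Multiplying $V$ by a zero-free function, we may assume that $W$ is a monic polynomial $P$ of degree $M$ with zeros in $D_8$.

*Step 1: a bounded basis.* Put $\lambda=\max(1,\max_k|Q_k|^{1/k})$. The function $\log\lambda+\log|P|$ is subharmonic, and its $L^1(D_8)$-norm is at most $Ca$. So its gradient has $L^1(D_7)$-norm at most $Ca$. The same holds for $\log|P|$. Hence some circle $|z|=t\in(6,7)$ avoids the zeros of $P$ and satisfies
$$\int_{|z|=t}(\lambda+|\nabla\log\lambda|)\,|dz|\le Ca .$$

For a solution $v$ of (2.2), the quantity $\sum_{j<m}\lambda^{-j}|v^{(j)}|$ has logarithmic derivative at most $C(\lambda+|\nabla\log\lambda|)$ along this circle. Take the solutions whose initial data at one point form the identity matrix, and multiply them by $P^{1/m}$. By the maximum principle we obtain a basis $y_1,\dots,y_m$ of $V$ with Wronskian $P$ and
$$|y_j|\le e^{Ca}\quad\text{on }\overline{D_6}.$$

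Let $y=\sum c_jy_j$, normalised so that $\max|c_j|=1$. Replace a $y_j$ with $|c_j|=1$ by $y$ in the Wronskian. Since $\max_{|z|=1}|P|\ge1$, Cauchy's estimates give $\sup_{D_2}|y|\ge e^{-Ca}$. Jensen's formula now proves (a).

*Step 2: approximation.* Write $P=P_1P_2$, where $P_1$ is monic and has the zeros of $P$ in $D_5$. Then $|P_1|\ge1$ for $|z|=6$, and $|P_2|\ge1$ on $D_4$. Let $K=\lceil C_1a\rceil$, and let $\tilde y_j$ be the Hermite interpolation polynomial of $y_j$ at the zeros of $z^KP_1^{m+2}$. Hermite's formula on $|z|=6$ gives
$$y_j-\tilde y_j=P_1^{m+2}e_j,\qquad|e_j|\le e^{Ca}(5/6)^K\quad\text{on }D_5 .$$
On $D_4$, the minors of the two systems therefore satisfy
$$\tilde W=P+P_1^2s_0,\qquad\tilde W_j=W_j+P_1^2s_j\quad(1\le j\le m),$$
with holomorphic $s_j$ bounded by $e^{Ca}(5/6)^K$. Choose $C_1$ large, depending only on $n$. Then $\tilde W$ and $P$ have the same zeros in $D_4$, and
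$$\tilde A_j-A_j=\pm\frac{P_1s_j-W_js_0/P_2}{P_2+P_1s_0}$$
is holomorphic and bounded by $1$ there. The degree of $\tilde W$ is at most $Ca$.

*Step 3: proof of (b).* Put $I(z)=\sum|z-z_i|^{-1}$, summed over the zeros of $P$. Apply (2.3) to $\tilde A_j$. The terms involving only zeros outside $D_4$ are holomorphic in $D_4$. On $D_3$, the other terms have sum at most $CI(I+a)^{j-1}$, and $|A_j|\le C(I+a)^j$.

For $h=P^{1/m}$ we have $|h^{(l)}/h|\le CI^l$. By (2.2) there is thus a holomorphic $H_k$ with
$$|Q_k-H_k|\le CI(I+a)^{k-1}\quad\text{on }D_3 .$$
Since $\int_{D_3}I\,dA\le CM$, Hölder's inequality gives (b). ∎

### 4.2. Rescaling

Let $f$ have order $\rho\ge1$. We may assume that $d=\min d_k>0$ and that $\limsup N_1/T$ is finite. Fix
$$\kappa>\rho\limsup N_1(r)/T(r).$$
We must show that $\kappa\ge c\rho\,\omega_n(\rho)$.

Let $r$ run through Pólya peaks, and put $T=T(r)$. Let $Q_k$ be the coefficients (2.2) of the curve $f(re^\zeta)$ in the variable $\zeta=x+i\theta$. Normalise them by
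$$q_k=Q_k\,e^{-k\rho\zeta}(\rho T)^{-k}.$$

Take a square lattice containing $2\pi i$, with mesh between $1/(2\rho)$ and $1/\rho$. At each lattice point $\xi$, apply Lemma 4.1 in the variable $\rho(\zeta-\xi)$, making the choices periodically. Let $A_\xi$ and $B_\xi$ be the resulting numbers $a$ and $M$, divided by $Te^{\rho\operatorname{Re}\xi}$. We obtain holomorphic functions $H_{k,\xi}$ with
$$\rho^2\int_{D(\xi,3/\rho)}|q_k-H_{k,\xi}|^{1/k}dA\le C(B_\xi A_\xi^{k-1})^{1/k}. \tag{4.1}$$

We first note that $\limsup_rA_\xi$ is bounded uniformly in $\xi$, by a constant that may depend on $f$. Indeed, consider the Wronskians in $\zeta$ of the initial segments of $1,f_1/f_0,\dots,f_n/f_0$. As meromorphic functions of $z$ they have characteristic $O(T(|z|))$. Factor the differential operator into first order factors. This expresses $Q_k$ as a polynomial in the derivatives of the logarithms of these Wronskians, homogeneous of weight $k$ when the $j$-th derivative has weight $j$. By the differentiated Poisson–Jensen formula, the integral of $|Q_k|^{1/k}$ over $D(\xi,8)$ is $O(T(Cre^{\operatorname{Re}\xi}))$. The same bound holds for $M$, and (2.1) gives the claim.

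Take a lattice-periodic partition of unity $\chi_\xi$, with supports in $D(\xi,1/\rho)$ and $|\nabla\chi_\xi|\le C\rho$. Put $F_k=\sum_\xi\chi_\xi H_{k,\xi}$. The mean value inequality for $|H_{k,\xi}-H_{k,\xi'}|^{1/k}$ and (4.1) give
$$|\bar\partial F_k(\zeta)|\le C\rho\sum_{|\xi-\zeta|<1/\rho}B_\xi A_\xi^{k-1}. \tag{4.2}$$
In the same way, $|H_{k,\xi}|\le CA_\xi^k$ on $D(\xi,2/\rho)$.

Pass to a subsequence along which all $A_\xi$, $B_\xi$ and $F_k$ converge, and keep the notation for the limits. The limits are bounded and satisfy (4.2), and
$$F_k(\zeta+2\pi i)=e^{-2\pi ik\rho}F_k(\zeta).$$
The definition of $A_\xi$ and (4.1) give
$$A_\xi\le CB_\xi+C\sum_k\Big(\rho^2\!\int_{D(\xi,8/\rho)}|F_k|^{1/k}dA+\sum_{|\xi'-\xi|<9/\rho}(B_{\xi'}A_{\xi'}^{k-1})^{1/k}\Big). \tag{4.3}$$

Two more estimates hold, with sums taken over one period:
$$\sum_{\operatorname{Re}\xi=x}B_\xi\le C\kappa\quad\text{for every }x,\qquad\sum_{|\operatorname{Re}\xi|\le5/\rho}A_\xi\ge c\rho. \tag{4.4}$$
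The first follows from (2.1), because $W$ has at most $\rho N_1(te^{1/\rho})$ zeros in $D_t$.

For the second, convexity and (2.1) show that $tT'(t)$ is at least $(1-e^{-1}-o(1))\rho T$ at $t=r$. It is at most $(e^{-3}+o(1))\rho T$ at $t=re^{-4/\rho}$. So some hyperplane has at least $\rho T/2$ preimages with $-4/\rho\le x\le0$, and Lemma 4.1(a) applies.

We now smooth these quantities. Put
$$a(\zeta)=\sum_\xi e^{-\rho|\zeta-\xi|}A_\xi,\qquad b(\zeta)=\sum_\xi e^{-\rho|\zeta-\xi|}B_\xi,\qquad\mathcal S\phi(\zeta)=\rho^2\!\int e^{-\rho|t|}\phi(\zeta+t)\,dA(t).$$
The functions $a$ and $b$ are bounded and periodic, and $b(\zeta+t)\le e^{\rho|t|}b(\zeta)$. By Young's inequality, $(BA^{k-1})^{1/k}\le\epsilon A+C_\epsilon B$ for every $\epsilon>0$. So after summing (4.3) we can absorb its last term. We obtain
$$a\le Cb+C\sum_k\mathcal S\big(|F_k|^{1/k}\big),\qquad|\bar\partial F_k|\le C\rho\,b\,a^{k-1}. \tag{4.5}$$
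From (4.4),
$$b\le C\kappa,\qquad\int_0^{2\pi}b(x+i\theta)\,d\theta\le\frac{C\kappa}\rho,\qquad\int_0^{2\pi}a(i\theta)\,d\theta\ge c. \tag{4.6}$$

### 4.3. The lower bound

*Proof of Theorem 1.3.* Put $d\nu=(\rho/\kappa)\,b\,dA$. By (4.6), $\nu$ has density at most $C\rho$, and the projection of one period of $\nu$ to the $x$-axis has density at most $C$. Hence Lemma 2.1 applies to the restriction of $\nu$ to any set of diameter at most $20$. By (4.5),
$$\bar\partial F_k\,dA=\kappa\,\phi_k\,d\nu,\qquad|\phi_k|\le Ca^{k-1}.$$

For functions of periodic modulus, let $\|\phi\|_p$ be the supremum of the $L^p(\nu)$-norms over the boxes $|x-x_0|\le1$, $0\le\theta\le2\pi$. Each box has measure at most $C$. A translation by $t$ increases this norm by a factor of at most $e^{\rho|t|/p}$. By Minkowski's inequality,
$$\|\mathcal S\phi\|_p\le C\|\phi\|_p\qquad(p\ge2). \tag{4.7}$$

Let $\beta_k\in(0,1)$ be the fractional part of $k\rho$, and put
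$$K_k(\zeta)=\frac{e^{(1-\beta_k)\zeta}}{e^\zeta-1}.$$
This kernel has the same multiplier as $F_k$ under $\zeta\mapsto\zeta+2\pi i$. It has residue $1$ at $0$, and away from its poles it is bounded by $Ce^{-d_k|x|}$. We have
$$F_k(\zeta)=\frac\kappa\pi\int K_k(\zeta-\xi)\,\phi_k(\xi)\,d\nu(\xi), \tag{4.8}$$
where the integral is over a horizontal strip of height $2\pi$. Indeed, the difference of the two sides is a bounded entire function with multiplier different from $1$, so it vanishes.

We use (4.8) twice: first in $L^p(\nu)$, to bound $a$ near the zeros of the Wronskian, and then on vertical segments.

For $\zeta$ in a box, (4.8) is $\kappa/\pi$ times the Cauchy transform of $\phi_k\nu$ over a bounded neighbourhood of the box, plus a remainder. The remainder is at most $C\kappa\|\phi_k\|_1/d_k$. Put
$$p=2m,\qquad X=\|a\|_p<\infty,\qquad Y=\kappa(L+1/d).$$
Lemma 2.1 gives
$$\|F_k\|_{p/k}\le CY\|\phi_k\|_{p/k}\le CYX^{k-1}.$$
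By (4.5), (4.6) and (4.7),
$$X\le C\kappa+C\sum_kY^{1/k}X^{1-1/k}.$$
Since $\kappa\le Y$, it follows that $X\le CY$.

Next,
$$\int_0^{2\pi}|K_k(x+i\theta)|\,d\theta\le C\big(e^{-d_k|x|}+\log^+(1/|x|)\big).$$
The projection of $\nu$ has bounded density, so the Cauchy–Schwarz inequality controls the logarithm. By (4.8), for every $x$,
$$\int_0^{2\pi}|F_k(x+i\theta)|\,d\theta\le\frac{C\kappa\|\phi_k\|_2}{d_k}\le\frac{C\kappa Y^{k-1}}{d_k}.$$

Integrate the first inequality of (4.5) over the segment $x=0$, $0\le\theta\le2\pi$, and use (4.6). This gives
$$c\le C\kappa+C\sum_k\Big(\frac{\kappa Y^{k-1}}{d_k}\Big)^{1/k}.$$
Each term of the sum is at least $\kappa$. So for some $k$,
$$\kappa^k(L+1/d)^{k-1}\ge c\,d_k .$$

If $dL\ge1$, this gives
$$\kappa\ge c\,d_k^{1/k}L^{1/k-1}\ge c\,d_k(1+d_kL)^{1/k-1}\ge c\rho\,\omega_n(\rho).$$
If $dL<1$, it gives $\kappa^k\ge c\,d^k$, and $d\ge\rho\,\omega_n(\rho)$. In both cases $\kappa\ge c\rho\,\omega_n(\rho)$. This proves Theorem 1.3, and with it Theorem 1.1. ∎
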